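\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}\newcommand{\cV}{\mathcal V}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}\newcommand{\cB}{\mathcal B}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pa}{\partial}\newcommand{\ve}{\varepsilon}
\newcommand{\Pf}{\noindent{\bf Proof.} }
\newcommand{\BBox}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Degasperis--Procesi and Novikov equations on the circle]
{Action-angle variables for the Degasperis--Procesi and Novikov equations on the circle}
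\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We integrate the periodic Degasperis--Procesi and Novikov equations for all data with positive momentum in $H^\sigma$, $\sigma\ge1$, with no smallness assumption. A homeomorphism of the whole phase space turns each flow into a rotation of a sequence. Hence every such solution is almost periodic in time, quasi-periodic solutions are dense, and every periodic traveling wave with positive momentum is orbitally stable, also under subharmonic perturbations. The proof starts from the divisor of a third-order operator with small coefficients. The divisor shows that the actions generate a torus action, and this action is then linearized globally.
\end{abstract}

\maketitle

\begin{quotation}
\begin{center}{\bf Table of Contents}\end{center}
{\footnotesize
\noindent 1. Introduction and main results\\
2. Floquet solutions and ovals\\
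3. Asymptotics of the ovals\\
4. The divisor and the torus action\\
5. The Birkhoff map\\
6. The Degasperis--Procesi and Novikov flows}
\end{quotation}

\section{Introduction and main results}

\subsection{Introduction}
This paper concerns the equations
\begin{equation}\label{eq}
m_t+u^km_x+3u^{k-1}u_xm=0,\qquad m=u-u_{xx},\qquad x\in\R/\ell\Z,
\end{equation}
where $\ell>0$ and $k\in\{1,2\}$. The case $k=1$ is the {\it Degasperis--Procesi (DP) equation} \cite{DP99}, and $k=2$ is the {\it Novikov equation} \cite{N09}. The momentum $m$ ranges over
$$
\cP^\sigma=\{m\in H^\sigma(\R/\ell\Z,\R):\ m>0\},\qquad \sigma\ge1 .
$$
A solution is a continuous curve in $H^\sigma$ that satisfies \eqref{eq} in distributions. Solutions with positive momentum are global \cite{Y03}, \cite{T11}. The problem is to describe them for all times.

For the Camassa--Holm equation, whose Lax operator has order two, Constantin and McKean \cite{CM99} solved this problem. The Lax operators of \eqref{eq} have order three and are not self-adjoint \cite{DHH02}, \cite{HW08}, and much less is known. Hou, Zhao, Fan and Qiao \cite{HZFQ13} constructed algebro-geometric DP solutions. Close to a constant, Feola, Giuliani and Pasquali \cite{FGP19} bounded the Sobolev norms of DP solutions and proved that the formal Birkhoff normal form preserves the actions. Feola, Giuliani and Procesi \cite{FGP20} found small quasi-periodic solutions by KAM theory. Geyer and Pelinovsky \cite{GP24} reduced the co-periodic stability of smooth DP waves to a criterion that they checked partly numerically. To our knowledge, neither a linearization of the periodic flows nor almost periodicity of all their solutions was known, even near a constant.

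Our starting point is the work of Badanin and Korotyaev \cite{BK26} on the good Boussinesq equation, which builds on McKean \cite{McK81} and P\"oschel and Trubowitz \cite{PT87}. They prove:

\smallskip\noindent{\it
Near zero, the coefficients of a periodic third-order operator are analytically parametrized by the eigenvalues and norming constants of the problem $y(0)=y(1)=y(2)=0$, that is, by the divisor.}
\smallskip

\noindent Their idea is that the spectral data at the double points form an analytic perturbation of the Fourier transform, whose gradients are products of solutions of the equation and of its transpose. We use this idea, for small coefficients, to prove an {\it identity}: the flow of each action has period $2\pi$. Identities extend to large coefficients by analyticity, and this one gives a global torus action.

Other ingredients also have a history. The Liouville transformations relating \eqref{eq} to the Kaup--Kupershmidt and Sawada--Kotera hierarchies appear in \cite{DHH02}, \cite{HW08}, \cite{KLOQ17}. The factorized operator is that of Fordy and Gibbons \cite{FG80}. Actions as areas and the canonical nature of the divisor go back to Flaschka and McLaughlin \cite{FM76}. The picture of ovals for positive weights is modeled on Kenyon and Okounkov \cite{KO06}. Zung \cite{Z05} related convergence of normal forms to torus actions, and we linearize the action by Bochner's averaging and a Koenigs limit. For KdV, Birkhoff coordinates are constructed in \cite{KP03} and, locally, in \cite{KuP10}.

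\subsection{Actions}
Let $\T=\R/\Z$, with variable $y$ and $\pa=d/dy$. Put $\av f=\int_0^1f\,dy$, $e_n=e^{2\pi iny}$ and $\hat f(n)=\av{fe_{-n}}$. The $L^2$ norm is $\|\cdot\|$. Let $\cH^s=H^s(\T,\R)$ and $\cH=\cH^0$. A subscript $0$ marks the subspace of zero mean. The leaves $\av w={\rm const}$ in $\cH$ carry the Gardner form $\Omega$:
\begin{equation}\label{Om}
\Omega(\xi,\xi_1)=\av{\xi\cdot\pa^{-1}\xi_1},\qquad X_F=-\pa\nabla F,\qquad dF=\Omega(X_F,\cdot).
\end{equation}
We use the same formulas for vector functions. Consider the system
\begin{equation}\label{sys}
\psi_j'=v_j\psi_j+\zeta\psi_{j+1},\qquad j\in\Z/3\Z,
\end{equation}
with coefficients $(v_{-1},v_0,v_1)=v(w):=(-w,0,w)$, $w\in\cH$.

For $n\in\Z_0=\Z\setminus\{0\}$, let $\Gamma_n$ be the set of triples $(\R\psi(0),\eta,\kappa)\in\R P^2\times\R^2$ such that $\psi$ is a real solution of \eqref{sys},
\begin{equation}\label{Gam}
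\zeta=e^\eta\,{\rm sign}\,n,\qquad \psi(y+1)=\tau\psi(y),\qquad \tau=(-1)^ne^\kappa,
\end{equation}
and $\psi_0$ has exactly $|n|$ zeros in $[0,1)$. The projection $O_n$ of $\Gamma_n$ to the $(\eta,\kappa)$ plane is the $n$-th {\it oval}.

\begin{theorem}\label{T1}
For all $w\in\cH$ and $n\in\N$ the set $\Gamma_n$ is a circle. With a suitable orientation, the actions
\begin{equation}\label{In}
I_n=\frac3{2\pi}\oint_{\Gamma_n}\kappa\,d\eta
\end{equation}
are real analytic on $\cH$. Their Hamiltonian flows commute and are $2\pi$-periodic, and
\begin{equation}\label{trw}
\|w-\av w\|^2=4\pi\sum_{n\ge1}nI_n(w).
\end{equation}
\end{theorem}

\subsection{The Birkhoff map}

\begin{theorem}\label{T2}
There is a map $\cB:\cH\to\cH_0$ such that $w\mapsto\av w+\cB(w)$ is a real analytic diffeomorphism of $\cH^s$ for every $s\ge0$. It commutes with translations and preserves $\Omega$ on each leaf. Moreover, $z=\cB(w)$ satisfies
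$$
|\hat z(n)|^2=2\pi nI_n(w),\qquad n\in\N.
$$
\end{theorem}

\subsection{Dynamics}
Let $h^s$ be the space of complex sequences with $\sum_{n\ge1}n^{2s}|z_n|^2<\infty$. Put $r(m)=(\int_0^\ell m^{k/3}dx)^{3/k}$. The main result is the following.

\begin{theorem}\label{T3}
Let $k\in\{1,2\}$ and $\ell>0$. There is a map $m\mapsto(r(m),(z_n(m))_{n\ge1})$ which is a homeomorphism of $\cP^\sigma$ onto $(0,\infty)\times h^{\sigma-1}$ for every $\sigma\ge1$ and has the following properties. The translation $m\mapsto m(\cdot+h)$ multiplies $z_n$ by $e^{2\pi inh/\ell}$. Each $m(0)\in\cP^\sigma$ gives a unique global solution of \eqref{eq}, and
\begin{equation}\label{rot}
r(m(t))=r(m(0)),\qquad z_n(m(t))=e^{-i\varpi_nt}z_n(m(0)).
\end{equation}
The frequencies $\varpi_n$ are real continuous functions of $r$ and $(|z_j|)_{j\ge1}$.
\end{theorem}

Denote by $\cT(m)$ the set of momenta with the same $r$ and the same moduli $|z_n|$ as $m$.

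\begin{corollary}\label{C}
Let $k\in\{1,2\}$ and $\sigma\ge1$.

i) Every solution in $\cP^\sigma$ is an almost periodic function $\R\to H^\sigma$ in the sense of Bohr. Moreover, $\sup_t\|m(t)\|_{H^\sigma}<\infty$ and $\inf_{x,t}m>0$.

ii) Smooth data with quasi-periodic solutions are dense in $\cP^\sigma$.

iii) Each torus $\cT(m)$ is Lyapunov stable in $H^\sigma$. If $m$ is a traveling wave, then $\cT(m)$ is the set of its translates, so $m$ is orbitally stable.
\end{corollary}

\noindent{\bf Remark.}
1) The DP equation with linear dispersion reduces to \eqref{eq} on adding a constant to $u$ and moving the frame. Thus its small smooth solutions are covered.

\noindent 2) The coordinates come from a map that is canonical for \eqref{Om}. We make no claim about the constant Poisson structure of DP. Momenta that vanish or are singular measures, such as peakons, are not treated.

\noindent 3) In iii), $\ell$ may be any multiple of the minimal period. As we recall it, \cite{EJL24} reports a long-wave instability of small Novikov waves of large wave number, which is hard to reconcile with iii). A formal Stokes expansion, not used below, agrees with iii): the effective nonlinear coefficient changes sign at the wave number $\sqrt3$, together with the group velocity dispersion.

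\medskip
Section 2 constructs the ovals and computes gradients. Section 3 estimates the distant ovals. Section 4 treats the divisor and proves Theorem \ref{T1}. Theorem \ref{T2} is proved in Section 5, and Theorem \ref{T3} and Corollary \ref{C} in Section 6.

\section{Floquet solutions and ovals}

\subsection{Oscillating solutions}
In Sections 2--4 the coefficients of \eqref{sys} range over the larger space
$$
\cV=\{v\in L^2(\T,\R^3):\ v_{-1}+v_0+v_1=0\},
$$
and $\Gamma_n$, $O_n$, $I_n$ are defined as above for $n\in\Z_0$. The transposed system is
\begin{equation}\label{tsys}
-\chi_j'=v_j\chi_j+\zeta\chi_{j-1}.
\end{equation}
Solutions of the two systems satisfy
\begin{equation}\label{cons}
(\chi_j\psi_j)'=\zeta(\chi_j\psi_{j+1}-\chi_{j-1}\psi_j),
\end{equation}
so $\chi\cdot\psi$ is constant. Put $p_j=\int_0^yv_j$, $\tilde\psi_j=e^{-p_j}\psi_j$, $\tilde\chi_j=e^{p_j}\chi_j$. Then
\begin{equation}\label{gauge}
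\tilde\psi_j'=\zeta a_j\tilde\psi_{j+1},\qquad
\tilde\chi_j'=-\zeta a_{j-1}\tilde\chi_{j-1},\qquad a_j=e^{p_{j+1}-p_j}>0 .
\end{equation}
Let $\cC$ be the Banach space of continuous $p:[0,1]\to\R^3$ with $p(0)=0$ and $\sum p_j=0$, extended by $p(y+1)=p(y)+p(1)$. Through \eqref{gauge} both systems make sense for $p\in\cC$. The monodromy matrix $M:\psi(0)\mapsto\psi(1)$ is entire in $(\zeta,p)$.

Let $\zeta\in\R\setminus\{0\}$. The transfer matrix of \eqref{sys} from $y$ to $y_1$ has positive entries when $\zeta(y_1-y)>0$. By the Perron--Frobenius theorem there are positive Floquet solutions $\psi^+,\chi^+$ with simple multipliers $\tau^+$ and $1/\tau^+$. We call a nonzero real Floquet solution {\it oscillating} if it is not a multiple of one of these. Comparing multipliers gives $\chi^+\cdot\psi=0$ and $\chi\cdot\psi^+=0$ for oscillating $\psi,\chi$. Therefore
\begin{equation}\label{osc}
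\text{at a zero of one component, the other two do not vanish.}
\end{equation}
So the zeros of $\tilde\psi_j$ are simple, and their number per period is locally constant in continuous families of real Floquet solutions. By Rolle's theorem and \eqref{gauge}, this number does not depend on $j$.

\begin{lemma}\label{L21}
For $p$ in a bounded subset of $\cC$ we have $C^{-1}\le|\zeta|\le C|n|$ on $\Gamma_n$.
\end{lemma}

\Pf Each $\tilde\psi_j$ vanishes somewhere in $[0,1]$, so on this interval $\max|\tilde\psi_j|\le C|\zeta|\max|\tilde\psi_{j+1}|$. Using this three times gives the lower bound.

Let $|\zeta|\ge1$. The positive transfer matrices of \eqref{gauge} over subintervals of $[-1,2]$ of length $1/|\zeta|$ have entries in $[C^{-1},C]$. Hence the components of $\tilde\chi^+$ are comparable on $[0,1]$. Let $J\subset[0,1]$ be an interval on which no component of $\psi$ vanishes. Up to sign, $\tilde\psi_j,\tilde\psi_{j+1}>0>\tilde\psi_{j+2}$ on $J$ for some $j$. The relation $\chi^+\cdot\psi=0$ gives $-\tilde\psi_{j+2}\ge c\tilde\psi_j$ with $c>0$. The ratio $R=\tilde\psi_{j+1}/\tilde\psi_j$ then satisfies
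$$
R'/\zeta=a_{j+1}\tilde\psi_{j+2}/\tilde\psi_j-a_jR^2\le-c(1+R^2).
$$
Thus $|J|\le C/|\zeta|$. The zeros cut $[0,1]$ into at most $3|n|+1$ such intervals. \BBox

\begin{lemma}\label{L22}
Let $\psi$ be oscillating with multiplier $\tau$. Let $\chi\ne0$ be a real solution of \eqref{tsys} with multiplier $1/\tau$. Then
$$
A=\chi\cdot\psi,\qquad B=\zeta\sum_j\av{\chi_j\psi_{j+1}}
$$
do not both vanish.
\end{lemma}

\Pf Since $\tau\ne\tau^+$, the solution $\chi$ is oscillating. By \eqref{cons}, $\zeta\av{\chi_j\psi_{j+1}}=B/3$ for each $j$. Suppose $A=B=0$. Then there are $1$-periodic $C^1$ functions $F_j$, $j\in\Z/3\Z$, with
$$
F_j'=\zeta\chi_j\psi_{j+1},\qquad F_j-F_{j-1}=\chi_j\psi_j .
$$
Let $F_j(y_0)$ be the maximum over both variables. Then $\chi_j\psi_{j+1}=0$ at $y_0$. If $\chi_j(y_0)=0$, then $F_{j-1}(y_0)$ is also maximal, and \eqref{osc} gives $\psi_j(y_0)=0$. If $\psi_{j+1}(y_0)=0$, then $F_{j+1}(y_0)$ is maximal, and so $\chi_{j+1}(y_0)=0$.

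In both cases there is $l$ such that $\chi_l(y_0)=\psi_l(y_0)=0$ and both $F_l$ and $F_{l-1}$ are maximal at $y_0$. The number $b=\zeta^2\chi_{l-1}(y_0)\psi_{l+1}(y_0)$ is nonzero by \eqref{osc}, and \eqref{gauge} gives
$$
F_l'(y_0+t)=-bt+o(t),\qquad F_{l-1}'(y_0+t)=bt+o(t).
$$
So one of the two functions has a strict local minimum at $y_0$, a contradiction. \BBox

\subsection{Gradients}
A {\it variation} of a Floquet solution $\psi$ in the direction $\xi\in\cV$ is a triple $(\delta\psi,\delta\eta,\delta\kappa)$ with
\begin{equation}\label{var}
\begin{gathered}
\delta\psi_j'=v_j\delta\psi_j+\zeta\delta\psi_{j+1}+\zeta\,\delta\eta\,\psi_{j+1}+\xi_j\psi_j,\\
\delta\psi(y+1)=\tau(\delta\psi+\delta\kappa\,\psi)(y).
\end{gathered}
\end{equation}

\begin{lemma}\label{L23}
i) For each $p\in\cC$ the set $\Gamma_n$ is a circle. Locally in $p$ it has a regular parametrization $(\R\psi(0),\eta,\kappa)(s,p)$, analytic in both variables. At a point of $\Gamma_n$, two variations in the same direction differ by a linear combination of $(\psi,0,0)$ and $(\psi_s,\eta_s,\kappa_s)$.

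ii) There is a solution $\chi$ of \eqref{tsys} with multiplier $1/\tau$, possibly zero and analytic in $(s,p)$, such that $A=3\eta_s$, $B=3\kappa_s$. Every variation in the direction $\xi$ satisfies
\begin{equation}\label{grad}
3(\eta_s\delta\kappa-\kappa_s\delta\eta)=\sum_j\av{\chi_j\psi_j\xi_j}.
\end{equation}
\end{lemma}

\Pf i) Consider $\mathcal F(\psi(0),\eta,\kappa)=(M-\tau)\psi(0)$. Regard a covector as the value $\chi(1)$ of a solution of \eqref{tsys}. It annihilates the range of $M-\tau$ exactly when $\chi$ has multiplier $1/\tau$. In that case variation of constants gives
\begin{equation}\label{dF}
\chi(1)\cdot d\mathcal F=B\delta\eta-A\delta\kappa,\qquad
\chi(1)\cdot(d_vM\,\xi)\psi(0)=\sum_j\av{\chi_j\psi_j\xi_j}.
\end{equation}
By Lemma \ref{L22}, $d\mathcal F:\R^5\to\R^3$ is onto at every point of $\Gamma_n$. So $\Gamma_n$ is an analytic curve, and the kernel of $d\mathcal F$ is as stated.

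By Lemma \ref{L21}, $\eta$ and hence $\kappa$ are bounded on $\Gamma_n$, locally uniformly in $p$. The number of zeros is locally constant. Thus $\Gamma_n(p^0)$ is compact, and $\Gamma_n(p)$ lies in a tubular neighborhood of it when $p$ is near $p^0$. By the implicit function theorem $\Gamma_n(p)$ is a graph over $\Gamma_n(p^0)$, analytic in $p$. So the number of components does not depend on $p$.

For $p=0$ the oscillating solutions are $\psi_j={\rm Re}(C\omega^je^{\omega\zeta y})$, where $\omega=e^{2\pi i/3}$. Conditions \eqref{Gam} and the number of zeros force
\begin{equation}\label{node}
\zeta=\zeta_n^o=\frac{2\pi n}{\sqrt3},\qquad \kappa=\kappa_n^o=-\frac{\pi n}{\sqrt3},
\end{equation}
and $\arg C$ is free. This is one circle.

ii) The left side of \eqref{grad} vanishes on $\ker d\mathcal F$. Hence it equals $-\chi(1)\cdot d\mathcal F$ for a unique covector $\chi(1)$, analytic in $(s,p)$. It does not involve $\delta\psi(0)$, so $\chi$ has multiplier $1/\tau$. Now apply \eqref{dF}. \BBox

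Orient the circles $\Gamma_n$ continuously in $p$. The remaining choice of sign is made in Lemma \ref{L41}. Then $I_n$ is analytic on $\cC$. In particular, it is analytic and sequentially weakly continuous on $\cV$. It is also invariant under translations. Put
\begin{equation}\label{V}
V_{n,s}=-\big((\chi_j\psi_j)'\big)_j\in\cV_0 .
\end{equation}
For $\xi\in\cV_0$ the right side of \eqref{grad} equals $\Omega(V_{n,s},\xi)$. Differentiating \eqref{In} gives
\begin{equation}\label{Xn}
dI_n=\frac3{2\pi}\oint(\eta_s\delta\kappa-\kappa_s\delta\eta)\,ds,\qquad
X_n:=X_{I_n}=\frac1{2\pi}\oint V_{n,s}\,ds .
\end{equation}
By \eqref{cons}, $X_n:\cV\to\cV_0$ is analytic.

\subsection{Isospectral directions}

\begin{lemma}\label{L24}
Let $\psi,\chi,\zeta,\tau$ belong to the point $s$ of $\Gamma_n$. Let $\phi$ be a real Floquet solution of \eqref{sys} with parameter $\zeta_1\ne0$ and multiplier $\tau_1$. In each of the following cases $\phi$ has a variation in the direction $V_{n,s}$ such that $\delta\phi_j$ vanishes wherever $\psi_j$ does:

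i) $(\zeta_1,\tau_1)\ne(\zeta,\tau)$, with $\delta\eta=\delta\kappa=0$;

ii) $\phi=\psi$, with $(\delta\eta,\delta\kappa)=(\eta_s,\kappa_s)$.
\end{lemma}

\Pf Put $\varrho=\zeta_1/\zeta$. By \eqref{sys} and \eqref{tsys}, the equations
$$
F_j-F_{j-1}=\varrho^j\chi_j\phi_j,\qquad F_j'=\varrho^j\zeta_1\chi_j\phi_{j+1},\qquad (j,y)\in\Z\times\R,
$$
are compatible. They determine $F$ up to one constant. The functions $D_j=\varrho^{-j}\psi_jF_{j-1}$ satisfy
$$
D_j'-v_jD_j-\zeta_1D_{j+1}=\zeta(\chi_{j-1}\psi_j-\chi_j\psi_{j+1})\phi_j=(V_{n,s})_j\phi_j .
$$
The shifts $j\mapsto j+3$ and $y\mapsto y+1$ multiply $F$ by $\varrho^3$ and $\tau_1/\tau$, up to additive constants.

In case i) one of these factors differs from $1$. We normalize $F$ so that the corresponding constant is zero. The shifts commute, so the other constant is zero too. Take $\delta\phi=D$.

In case ii) the constants are $A=3\eta_s$ and $B/3=\kappa_s$. Take $\delta\phi_j=D_j-j\eta_s\psi_j$. This is $3$-periodic in $j$ and satisfies \eqref{var}. \BBox

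\section{Asymptotics of the ovals}

\subsection{Reduction at a double point}
Write $\psi_j=\omega^jW_1+\omega^{-j}W_2+W_3$ and $v_j=q\omega^{-j}+\bar q\omega^j$. The map $v\mapsto q$ identifies $\cV$ with $L^2(\T,\C)$, and $\|v\|^2=6\|q\|^2$. System \eqref{sys} becomes
\begin{equation}\label{W}
W'=(\zeta D+Q)W,\quad D={\rm diag}(\omega,\bar\omega,1),\quad
Q=Q(v)=\begin{pmatrix}0&q&\bar q\\ \bar q&0&q\\ q&\bar q&0\end{pmatrix}.
\end{equation}
We allow complex $\zeta,\kappa$, and any $Q$ in the space $\cQ$ of complex $L^2$ matrices with zero diagonal. Put
$$
W=e^{\kappa y}(e^{i\pi ny}f_1,\ e^{-i\pi ny}f_2,\ e^{i\pi ny}f_3)
$$
with periodic $f_j$. Then \eqref{W} reads
\begin{equation}\label{f}
\begin{aligned}
(\pa+\alpha)f_1&=b_{12}f_2+b_{13}f_3,&\qquad \alpha&=\kappa+i\pi n-\omega\zeta,\\
(\pa+\beta)f_2&=b_{21}f_1+b_{23}f_3,& \beta&=\kappa-i\pi n-\bar\omega\zeta,\\
(\pa+\gamma)f_3&=b_{31}f_1+b_{32}f_2,& \gamma&=\kappa+i\pi n-\zeta .
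\end{aligned}
\end{equation}
Here $b_{j2}=Q_{j2}e_{-n}$, $b_{2j}=Q_{2j}e_n$, and $b_{jl}=Q_{jl}$ otherwise. The pair $(\alpha,\beta)$ is the image of $(\zeta-\zeta_n^o,\kappa-\kappa_n^o)$ under an invertible linear map independent of $n$.

\begin{lemma}\label{L31}
For each $Q^0\in\cQ$ there are $N\ge0$ and a ball about $Q^0$ with the following property. For $Q$ in the ball, $|n|>N$ and $|{\rm Im}\,s|<1$, problem \eqref{f} has exactly one solution with
$$
\av{f_1}=e^{is},\qquad\av{f_2}=e^{-is},\qquad|\alpha|,|\beta|\le\tfrac14 .
$$
It is holomorphic in $(s,Q)$, and
\begin{equation}\label{l2}
\sum_{|n|>N}\sup_s\big(|\alpha_n(s,Q)|^2+|\beta_n(s,Q)|^2\big)\le C .
\end{equation}
For $Q^0=0$ one may take $N=0$. If $Q=Q(v)$ with $v\in\cV$, then $s\in\R/\pi\Z$ is a regular parameter on $\Gamma_n(v)$.
\end{lemma}

\Pf Let $|\alpha|,|\beta|\le\frac12$. Then $|{\rm Re}\,\gamma|\ge|n|$. By Young's inequality the norms of $R=(\pa+\gamma)^{-1}$ as an operator $L^2\to L^2$, $L^2\to L^4$ and $L^{4/3}\to L^4$ are $O(|n|^{-1})$, $O(|n|^{-3/4})$ and $O(|n|^{-1/2})$. Eliminating $f_3$, we get for $f=(f_1,f_2)$
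$$
(\pa+{\rm diag}(\alpha,\beta))f=\mathbf Bf,\qquad \mathbf B_{jl}=b_{jl}+b_{j3}Rb_{3l}.
$$
Let $\|\cdot\|_*$ be the operator norm $H^{1/2}\to H^{-1/2}$. Since $H^{1/2}\subset L^4$,
\begin{equation}\label{Bs}
\|\mathbf B\|_*\le\|Q_{12}e_{-n}\|_*+\|Q_{21}e_n\|_*+C|n|^{-1/2}\|Q\|^2 .
\end{equation}
Multiplication operators satisfy $\|b\|_*\le C\|b\|$ and $\|e_n\|_*\le C|n|^{-1/2}$. Approximating $Q^0$ by a trigonometric polynomial, we choose $N$ and the ball so that the right side of \eqref{Bs} is at most a small absolute constant $\ve$. If $Q^0=0$, then $N=0$ will do.

Let $G=(\pa+{\rm diag}(\alpha,\beta))^{-1}(1-\av\cdot)$. It is uniformly bounded from $H^{-1/2}$ to $H^{1/2}$. The nonzero Fourier modes of the equation give $f=(1-G\mathbf B)^{-1}\av f$. Its mean gives
\begin{equation}\label{ab}
\alpha=S_{11}+S_{12}e^{-2is},\qquad\beta=S_{22}+S_{21}e^{2is},
\end{equation}
where the matrix $S=S(\alpha,\beta,Q)$ acts on $a\in\C^2$ by
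$$
Sa=\av{\mathbf Ba}+\av{\mathbf BG(1-\mathbf BG)^{-1}\mathbf Ba}.
$$
This matrix is holomorphic and $O(\ve)$. So its derivatives in $\alpha,\beta$ are $O(\ve)$ for $|\alpha|,|\beta|\le\frac14$. The contraction principle solves \eqref{ab} uniquely and holomorphically. By \eqref{f}, the $f_j$ are holomorphic also with values in $C(\T)$.

The sequence $h_n=\|b_{12}\|_{H^{-1/2}}^2+\|b_{21}\|_{H^{-1/2}}^2$ is the convolution of an $\ell^1$ sequence with a sequence of size $(1+|n|)^{-1}$. Hence $\|h\|_{\ell^2}\le C\|Q\|^2$. Both $\mathbf B$ and its transpose send constant unit vectors to elements of $H^{-1/2}$ of norm $O(h_n^{1/2}+|n|^{-3/4})$. Therefore
$$
|S|\le|\hat Q_{12}(n)|+|\hat Q_{21}(-n)|+C(h_n+|n|^{-1}),
$$
which proves \eqref{l2}.

Let $v$ and $s$ be real. The symmetry $W\mapsto(\bar W_2,\bar W_1,\bar W_3)$ and uniqueness show that $\beta=\bar\alpha$ and that $\psi,\zeta,\kappa$ are real. By \eqref{Bs} the construction applies to $tv$ for $0\le t\le1$. So $\psi_0$ has $|n|$ zeros per period, as it does for $t=0$. The normalization $\av{f_1}=e^{is}$ makes the resulting map $\R/\pi\Z\to\Gamma_n(v)$ an injective immersion. Since $\Gamma_n(v)$ is a circle, it is a diffeomorphism. \BBox

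\subsection{Sums of the Hamiltonian fields}

\begin{lemma}\label{L32}
Each point of $\cV$ has a complex neighborhood on which all $I_n$ and $X_n$ are holomorphic and $\sum|n||I_n|\le C$. At each point of it the series
$$
X_\theta=\sum_{n\in\Z_0}\theta_nX_n
$$
converges in $L^2$, uniformly for $\|\theta\|_\infty\le1$, and $\|X_\theta\|\le C\|\theta\|_\infty$. Consequently $\sum|n|I_n$ and $X_\theta$ are holomorphic there.
\end{lemma}

\Pf Section 2 covers finitely many $n$, so let $|n|>N$. We have
$$
I_n=\pm\frac3{2\pi}\int_0^\pi(\kappa-\kappa_n^o)\frac{\zeta_s}\zeta\,ds,\qquad |\zeta|\ge|n| .
$$
Thus \eqref{l2} and Cauchy's estimate in $s$ give the first bound.

Let $h\in\cV$ be smooth and put $\mathbf h=Q(h)$. Then $\av{X_n\cdot h}=dI_n(h')$. The matrices $\mathbf h$ and $Q(v)$ commute. So the linearization of \eqref{W} in the direction $\mathbf h'-\zeta[D,\mathbf h]\in\cQ$ has the solution $\delta W=\mathbf hW$, $\delta\zeta=\delta\kappa=0$.

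By the contraction argument, a solution of the homogeneous linearized problem is determined by $\av{\delta f}\in\C^2$. It is therefore a combination of $(W,0,0)$ and $(W_s,\zeta_s,\kappa_s)$. Hence $\eta_s\delta\kappa-\kappa_s\delta\eta$ takes the same value in the directions $\mathbf h'$ and $\zeta[D,\mathbf h]$. By \eqref{Xn},
$$
\av{X_n\cdot h}=\pm\frac3{2\pi}\int_0^\pi(\zeta_s\delta\kappa-\kappa_s\delta\zeta)\,ds,
$$
where $\delta$ is now the derivative in the direction $[D,\mathbf h]$. This formula extends $X_n$ holomorphically.

On a smaller ball, Cauchy's formula in $Q$ and \eqref{l2} give $\sum_n\sup_s(|\delta\kappa|^2+|\delta\zeta|^2)\le C\|h\|^2$. Thus for $N_1\ge N$
$$
\sum_{|n|>N_1}|\av{X_n\cdot h}|\le C\|h\|\Big(\sum_{|n|>N_1}\sup_s(|\alpha_n|^2+|\beta_n|^2)\Big)^{1/2}.
$$
This proves the convergence and the bound. A bounded pointwise limit of holomorphic maps is holomorphic. \BBox

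\section{The divisor and the torus action}

\subsection{Small coefficients}
For small $v$ we parametrize all $\Gamma_n$ as in Lemma \ref{L31}. Put
$$
Z_0(v)=\av q,\qquad Z_n(v)=\frac1\pi\int_0^\pi\alpha_n(s,v)e^{2is}ds,\quad n\in\Z_0 .
$$
Part i) of the next lemma is the counterpart of the theorem of \cite{BK26}.

\begin{lemma}\label{L41}
The following holds near $v=0$.

i) The map $Z=(Z_n)_{n\in\Z}$ is a real analytic diffeomorphism onto a ball in $\ell^2(\Z)$.

ii) Let $n\in\Z_0$. If $Z_n=0$, then $O_n$ is a point and all $V_{n,s}$ vanish. This is the case for constant $v$. If $Z_n\ne0$, then $\Gamma_n$ projects diffeomorphically onto a Jordan curve $O_n$. With the proper orientation, $\frac{2\pi}3I_n$ is the area enclosed by $O_n$, and
\begin{equation}\label{quad}
I_n=\frac{3|\hat q(n)|^2}{2\pi|n|}+O(\|v\|^3).
\end{equation}

iii) $\Omega(V_{l,s_1},V_{n,s})=0$ for all $l,n,s_1,s$. If $Z_l(v)=0$, then $dZ_l(V_{n,s})=0$.
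\end{lemma}

\Pf i) By \eqref{l2}, $Z$ is analytic into $\ell^2$. By \eqref{ab},
\begin{equation}\label{alin}
\alpha_n=\hat q(n)e^{-2is}+O(\|v\|^2).
\end{equation}
So $dZ(0)$ is the Fourier transform, and the inverse function theorem applies.

ii) Differentiating \eqref{ab} with $\beta=\bar\alpha$ gives $\alpha_s=-2iS_{12}e^{-2is}+O(\ve)|\alpha_s|$. Along the loop, $dS_{12}/ds=O(\ve)|\alpha_s|=O(\ve)|S_{12}|$. So $S_{12}$ is constant up to a factor $1+O(\ve)$. Integrating by parts in the definition of $Z_n$, we obtain
$$
\alpha_s=-2iZ_ne^{-2is}(1+O(\ve)).
$$
This gives the description of $O_n$, and shows that its sense of rotation does not depend on $v$. If $Z_n=0$, then $A=B=0$, so $\chi=0$ by Lemma \ref{L22}.

For constant $Q$, the operators $\mathbf B_{12}$ and $\mathbf B_{21}$ shift frequencies by $-n$ and $n$, while $\mathbf B_{11}$, $\mathbf B_{22}$ and $G$ preserve them. Thus $S_{12}=0$ and $Z_n=0$. At the point \eqref{node} the area element of the $\alpha$ plane is $\pi|n|\,d\eta\,d\kappa$, so \eqref{alin} gives \eqref{quad}.

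iii) We may assume $Z_n\ne0$ and $(l,s_1)\ne(n,s)$. By ii) and $|\zeta-\zeta_n^o|=O(\ve)$, the two points have different pairs $(\zeta,\tau)$. By Lemmas \ref{L24} i) and \ref{L23} i), the derivative of $(\eta,\kappa)$ along $V_{n,s}$ at the point $s_1$ of $\Gamma_l$ is a multiple of the tangent vector $\pa_{s_1}(\eta,\kappa)$. Now \eqref{grad} gives the first claim. If $Z_l=0$, this tangent vector vanishes for all $s_1$, which gives the second. \BBox

By \eqref{Xn} and analyticity, the $I_n$ Poisson commute on all of $\cV$. Translation invariance gives $\av{X_n\cdot v}=dI_n(v')=0$ for smooth $v$. By density $\av{X_n\cdot v}=0$ for all $v$. So the flows of the $X_\theta$ preserve $\|v\|$, and on a small ball they exist for all times.

\subsection{The divisor}
Fix $n$. We have $\psi_0(0)=2\cos s+O(\|v\|)$. So for small $v$ there is a unique $s_n(v)$ near $\pi/2$ with $\psi_0(0)=0$. It is analytic in $v$, and $\pa_s\psi_0(0)\ne0$ there. For this solution $\psi_0(0)=\psi_0(1)=\psi_0(2)=0$. Hence $\zeta^3$ is a three-point eigenvalue, and $\kappa$ plays the role of the norming constant. The points
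$$
d_n(v)=(\eta_n,\kappa_n)=(\eta,\kappa)(s_n(v),v)\in O_n
$$
form the divisor.

We use the Liouville--Arnold theorem \cite[\S\S49--50]{A89} in the following form. Let $N$ commuting functions on a $2N$-dimensional manifold with symplectic form $d\lambda$ have a compact connected regular level. Then nearby levels are tori, and the integrals $\frac1{2\pi}\oint\lambda$ over a basis of their cycles have $2\pi$-periodic Hamiltonian flows.

\begin{lemma}\label{L42}
On a small ball in $\cV$ the flow of every $X_n$ is $2\pi$-periodic.
\end{lemma}

\Pf Let $\Sigma\subset\Z_0$ be finite. By Lemma \ref{L41}, the set
$$
\cM_\Sigma=\{v:\ Z_l(v)=0\ \text{ for all }\ l\notin\Sigma\cup\{0\}\}
$$
is a connected analytic manifold, and all $V_{n,s}$ and $X_n$ are tangent to it. By \eqref{alin}, the mean $\av v$ and the points $d_n$, $n\in\Sigma$, are coordinates on $\cM_\Sigma$ near $0$. The leaves $\av v={\rm const}$ of $\cM_\Sigma$ are symplectic near $0$, because $\Omega$ is an area form on each plane $\{q\in\C e_n\}$.

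Put $V_n=V_{n,s_n(v)}$. Apply Lemma \ref{L24}, with $\phi$ the eigenfunction at $d_l$. The variation obtained has $\delta\phi_0(0)=0$. The derivative of this eigenfunction along $V_n$ is another variation with that property. Since $\phi_0(0)=0$ and $\pa_s\phi_0(0)\ne0$, the two differ by a multiple of $(\phi,0,0)$. Therefore $V_n$ does not move $d_l$ for $l\ne n$, and it moves $d_n$ with velocity $(\eta_s,\kappa_s)$. Together with \eqref{grad} this gives, on each leaf,
\begin{equation}\label{Dar}
\Omega(V_n,\cdot)=\Omega'(V_n,\cdot),\quad n\in\Sigma,\qquad\text{where}\quad\Omega'=3\sum_{l\in\Sigma}d\eta_l\wedge d\kappa_l .
\end{equation}

Fix a small $\delta>0$. Let $|\av v|\ll\delta$, and consider the levels on which all $I_n$, $n\in\Sigma$, are close to $\delta^2$. Rescale by $\delta$ and use \eqref{quad}. We see that in the region $\|v\|=O(\delta)$ these levels are regular tori $T$ of dimension $|\Sigma|$. The flows of $X_n$, $n\in\Sigma$, act transitively on $T$.

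By Lemma \ref{L41} iii) and \eqref{grad}, the ovals have zero normal velocity under these flows. So they are the same at all points of $T$. In the divisor coordinates $T\subset\prod_{n\in\Sigma}O_n$. Both sets are compact connected manifolds of the same dimension, so they coincide. The $V_n$ span the tangent spaces of $T$.

Let $\gamma_n\subset T$ be the cycle on which only $d_n$ moves. By \eqref{Dar}, $\Omega-\Omega'$ vanishes on any cylinder swept out by $\gamma_n$ as the level varies in a leaf. Let $d\lambda=\Omega$. By Stokes' theorem, $\oint_{\gamma_n}\lambda$ equals, up to sign and an additive constant, three times the area inside $O_n$. That is $2\pi I_n$. By the Liouville--Arnold theorem, the time-$2\pi$ map of $X_n$ is the identity on an open subset of $\cM_\Sigma$.

By analyticity it is the identity on $\cM_\Sigma$. The union of the $\cM_\Sigma$ with $\Sigma\ni n$ is dense near $0$ by Lemma \ref{L41} i). \BBox

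\subsection{The global torus action}
For $\theta\in\ell^\infty(\Z_0,\R)$ let $\Phi^\theta$ be the time-one map of $X_\theta$.

\begin{lemma}\label{L43}
For all $v\in\cV$,
\begin{equation}\label{tr}
\tfrac12\|v-\av v\|^2=2\pi\sum_{n\in\Z_0}|n|I_n(v).
\end{equation}
If $\sum|n|J_n<\infty$, then the set $\cK=\{v:|\av v|\le C,\ |I_n(v)|\le J_n\ \forall n\}$ is compact. The maps $\Phi^\theta$ define a continuous action of the compact group $(\R/2\pi\Z)^{\Z_0}$ on $\cV$. They preserve $\av v$, $\Omega$ and the $I_n$, and commute with translations. Each point has a complex neighborhood on which they are holomorphic, uniformly bounded and continuous in $\theta$.
\end{lemma}

\Pf By Lemma \ref{L32}, the fields $X_\theta$ with $\|\theta\|_\infty\le C$ are uniformly Lipschitz on a small complex ball about $0$. The same holds on a complex neighborhood of any compact subset of $\cV$. They converge pointwise when $\theta$ converges boundedly and coordinatewise. By Gronwall's inequality so do their flows. With Lemma \ref{L42} this gives the action on a small ball.

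Let $T_hv=v(\cdot+h)$ and $\theta_n=2\pi|n|h$ mod $2\pi$. By \eqref{quad}, the two sides of \eqref{tr} have the same quadratic part, whose flow is $T_{-h}$. So $g=T_h\Phi^\theta$ satisfies $g(0)=0$ and $dg(0)={\rm id}$. If $h$ is rational, then $g^N={\rm id}$ for some $N$. The lowest nonlinear Taylor term of $g^N$ is $N$ times that of $g$, so $g={\rm id}$. By continuity this holds for all $h$.

On $\cM_\Sigma$ only finitely many $X_n$ are nonzero, and differentiation in $h$ gives $-v'=2\pi\sum|n|X_n(v)$. So the two sides of \eqref{tr} have the same differential along $\cV_0$ at the points of $\cM_\Sigma$. By density this holds near $0$. Both sides vanish on constants. Thus \eqref{tr} holds near $0$, and everywhere by analyticity.

By \eqref{tr}, a sequence in $\cK$ has a subsequence $v^j$ that converges weakly to some $v$. Then $I_n(v^j)\to I_n(v)$ for each $n$. Dominated convergence in \eqref{tr} gives $\|v^j\|\to\|v\|$. So $\cK$ is compact.

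Each trajectory of $X_\theta$ stays in such a set, so all the flows are complete. The time-$2\pi$ map of $X_n$ is analytic on $\cV$ and equals the identity near $0$, hence everywhere. The first paragraph now applies globally. \BBox

\noindent{\bf Proof of Theorem \ref{T1}.}
Put $(v^*)_j=-v_{-j}$. This is an orthogonal involution of $\cV$, and its fixed points are the $v(w)$. If $\chi$ solves \eqref{tsys}, then $(\chi_{-j})_j$ solves \eqref{sys} with $(v^*,-\zeta)$.

Let $v$ be small. A nonzero real solution of \eqref{f} with $|\alpha|\le\frac14$ has $\av{f_1}\ne0$, so it belongs to the loop of Lemma \ref{L31}. Hence $O_{-n}(v^*)$ is the reflection of $O_n(v)$ in the line $\kappa=0$. Thus $I_{-n}(v^*)=I_n(v)$, near $0$ and then everywhere.

It follows that $X_n+X_{-n}$ is tangent to the fixed subspace. There it equals $v(-\pa\nabla_wI_n)$, where $I_n(w)=I_n(v(w))$. Since $\|v(w)\|^2=2\|w\|^2$, the theorem follows from Lemmas \ref{L23} and \ref{L43}. \BBox

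\section{The Birkhoff map}

From now on $X_n=-\pa\nabla I_n(w)$ for $n\in\N$, and $\Phi^\theta$ is the resulting action of $\mathbb G=(\R/2\pi\Z)^\N$ on $\cH$. It has the properties listed in Lemma \ref{L43}.

\subsection{Preliminaries}

\begin{lemma}\label{L51}
Constants are fixed by $\mathbb G$. For $c\in\R$ and small $\xi\in\cH_0$,
$$
I_n(c+\xi)=\frac{|\hat\xi(n)|^2}{2\pi n}+O(\|\xi\|^3).
$$
\end{lemma}

\Pf By Lemma \ref{L41} and analyticity, $I_n(c)=0$. By translation invariance $\nabla I_n(c)$ is constant, so $X_n(c)=0$. For the same reason the quadratic term has the form $\sum_{l\ge1}h_{nl}(c)|\hat\xi(l)|^2/(2\pi l)$. The linearized flow rotates $\hat\xi(l)$ with speed $h_{nl}(c)$ and is $2\pi$-periodic. So $h_{nl}(c)$ is an integer, and by continuity it does not depend on $c$. For $c=0$ use \eqref{quad} with $q=iw/\sqrt3$. \BBox

\begin{lemma}\label{L52}
Let $F:\cH\to\cH$ be real analytic and commute with translations, and let $F(0)=0$. Then $F:\cH^s\to\cH^s$ is real analytic for every $s>0$.
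\end{lemma}

\Pf Let $P_j$ be the projection onto the frequencies $|n|\le2^j$, $j\ge0$, and let $P_{-1}=0$. Fix $w^0\in\cH^s$. The closed convex hull of all translates of all $P_jw^0$ is compact in $\cH$. So $F$ has a bounded holomorphic extension to its complex $2\delta$-neighborhood for some $\delta>0$. The extension commutes with translations.

Let $w$ be complex with $\|w-w^0\|_{H^s}<\delta$. Put $w_j=(P_j-P_{j-1})w$ and
$$
F_j=F(P_jw)-F(P_{j-1}w)=\int_0^1dF(P_{j-1}w+tw_j)w_j\,dt .
$$
Translate this identity and differentiate $N$ times with respect to the shift. Each derivative falls on a trigonometric polynomial of degree at most $2^j$. Cauchy's estimates give $\|F_j\|_{H^N}\le C_N2^{jN}\|w_j\|$. Using this for $N=0$ and for one $N>s$, we get
$$
2^{ls}\|(P_l-P_{l-1})F_j\|\le C\min\{2^{(l-j)s},2^{(j-l)(N-s)}\}\,2^{js}\|w_j\| .
$$
Summation gives $\|F(w)\|_{H^s}\le C\|w\|_{H^s}$. A bounded map into $H^s$ with holomorphic Fourier coefficients is holomorphic. \BBox

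\subsection{Linearization of the action}
\mbox{}\medskip

\noindent{\bf Proof of Theorem \ref{T2}.}
Average the field $E(w)=w-\av w$ with respect to Haar measure:
$$
Y(w)=\int_{\mathbb G}d\Phi^{-\theta}(\Phi^\theta w)\,E(\Phi^\theta w)\,d\theta .
$$
By Lemma \ref{L43}, $Y$ is a real analytic field tangent to the leaves. It is invariant under $\mathbb G$ and under translations. On each leaf the Lie derivative satisfies $L_E\Omega=2\Omega$. Since $\Phi^\theta$ preserves $\Omega$, also $L_Y\Omega=2\Omega$. Constants are fixed points of $\mathbb G$, so
\begin{equation}\label{Y}
Y(c+\xi)=\xi+O(\|\xi\|^2),\qquad\av\xi=0,
\end{equation}
uniformly for complex $(c,\xi)$ near any $(c^0,0)$ with $c^0\in\R$.

Apply $L_Y$ to $dI_n=\Omega(X_n,\cdot)$ and use $[Y,X_n]=0$. This shows that $dI_n(Y)-2I_n$ is constant on each leaf. It vanishes on constants. Thus the flow $\Psi^t$ of $Y$ satisfies
$$
I_n(\Psi^tw)=e^{2t}I_n(w).
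$$
By the compactness in Lemma \ref{L43} this flow is complete. By \eqref{trw}, $\Psi^{-t}w\to\av w$ as $t\to+\infty$. Define
$$
\cB(w)=\lim_{t\to+\infty}e^t\big(\Psi^{-t}w-\av w\big).
$$
By \eqref{Y}, $\xi(t)=\Psi^{-t}(c+\xi)-c$ satisfies $\dot\xi=-\xi+O(\|\xi\|^2)$. So the limit exists uniformly on a complex neighborhood of $(c^0,0)$, and $\cB(c+\xi)=\xi+O(\|\xi\|^2)$. Every backward trajectory enters such a neighborhood. Hence $\cB$ is analytic on $\cH$, and
$$
\cB\circ\Psi^t=e^t\cB .
$$

On the leaf through $c$, the map $\cB$ is a diffeomorphism near $c$. By the last identity it is a local diffeomorphism on the whole leaf. It is injective, because $\Psi^{-t}$ brings any two points close to $c$. It is onto $\cH_0$, because its range contains a ball and is invariant under dilations. Therefore $w\mapsto\av w+\cB(w)$ is an analytic diffeomorphism of $\cH$.

The maps under the limit sign preserve $\Omega$ and commute with translations, so $\cB$ does too. By Lemma \ref{L51},
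$$
I_n(w)=\lim_{t\to+\infty}e^{2t}I_n(\Psi^{-t}w)=\frac{|\hat z(n)|^2}{2\pi n}.
$$
Finally, apply Lemma \ref{L52} to the diffeomorphism and to its inverse. \BBox

\section{The Degasperis--Procesi and Novikov flows}

\subsection{The Hamiltonian}
Let $w\in\cH$ and $c=\av w>0$. Let $g,f$ be the unique periodic solutions of
\begin{equation}\label{fg}
g'+wg=1,\qquad -f'+wf=g,
\end{equation}
and put $H(w)=\frac12\av{g^2}$. The maps $w\mapsto f,g\in\cH^1$ are analytic. We have $\av{g\,\delta g}=\av{f(\delta g'+w\delta g)}=-\av{fg\,\delta w}$. Hence
$$
\nabla H=-fg ,
$$
and this is the full gradient, including the direction of constants.

\begin{lemma}\label{L61}
The function $H$ is invariant under $\mathbb G$.
\end{lemma}

\Pf For $v=v(w)$ and $\zeta=0$ we have $M={\rm diag}(e^{-c},1,e^c)$. So for small $\zeta$ there is a simple multiplier $e^{\kappa(\zeta)}$ near $1$, analytic in $(\zeta,v)$. Write its Floquet solution as $e^{\kappa y}\phi$ with periodic $\phi$ and $\av{\phi_0}=1$. From \eqref{sys} we get in turn
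$$
\phi_0=1+O(\zeta),\quad\phi_{-1}=\zeta g+O(\zeta^2),\quad\phi_1=-\zeta^2f+O(\zeta^3),\quad\kappa=\zeta\av{\phi_1}.
$$
Since $\av f=\av{f(g'+wg)}=\av{g^2}$, this gives $\kappa(\zeta)=-2H\zeta^3+O(\zeta^4)$.

For small real $\zeta\ne0$, Lemmas \ref{L21} and \ref{L24} i) provide a variation with $\delta\eta=\delta\kappa=0$ in each direction $V_{\pm n,s}$. The multiplier is simple, so its derivative in these directions is zero. By \eqref{Xn}, $dH(X_n)=0$. \BBox

Let $\mathcal L^\sigma=\{\varphi\in H^\sigma_{\rm loc}(\R,\R):\varphi(y+1)=\varphi(y)+\ell\}$. An element is determined by $w=\varphi'$, which has mean $\ell$, and by $\av\varphi=\int_0^1\varphi\,dy$. Consider in $\mathcal L^1$ the analytic ordinary differential equation
\begin{equation}\label{lag}
\varphi_t=fg=-\nabla H(w).
\end{equation}

\begin{lemma}\label{L62}
There is a real analytic translation invariant function $G$ on $\cH_0$ with the following property. Put $z=\cB(w)$ and $\vartheta(\varphi)=\av\varphi-G(z)$. Then \eqref{lag} is equivalent to
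\begin{equation}\label{lin}
\frac d{dt}\hat z(n)=-i\nu_n\hat z(n),\quad n\in\N,\qquad\frac{d\vartheta}{dt}=a,
\end{equation}
where $\nu_n$ and $a$ are real-valued, analytic, and depend only on the moduli $|\hat z(l)|$.
\end{lemma}

\Pf Put $\cB_c(\xi)=\cB(c+\xi)$ and $K(c,z)=H(c+\cB_c^{-1}z)$. Write $z_n=\hat z(n)$. By Theorem \ref{T2} and Lemma \ref{L61}, $K$ is invariant under rotations of the $z_n$. So $z_n\pa_{z_n}K=\bar z_n\pa_{\bar z_n}K$. In the complexification $z_n$ and $\bar z_n$ are independent, so $\pa_{\bar z_n}K$ is divisible by $z_n$. Thus $2\pi n\,\pa_{\bar z_n}K=\nu_nz_n$, with $\nu_n$ real, analytic and invariant. Equation \eqref{lag} gives $w_t=X_H$, hence $z_t=X_K$. This is the first part of \eqref{lin}.

Let $U=(\pa_c\cB_c)\circ\cB_c^{-1}$ at $c=\ell$. All $\cB_c$ preserve $\Omega$, so the form $\Omega(U,\cdot)$ is closed. It equals $dG$, where
$$
G(z)=\int_0^1\Omega(U(tz),z)\,dt .
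$$
This function is translation invariant. Differentiate $H(c+\xi)=K(c,\cB_c\xi)$ in $c$:
$$
\av{\nabla H}=\pa_cK+\Omega(X_K,U)=\pa_cK-dG(X_K).
$$
Since $\av\varphi_t=-\av{\nabla H}$, we obtain $\vartheta_t=a:=-\pa_cK$. This function is invariant under rotations because $K$ is. \BBox

\subsection{The Liouville transformation}
Let $m\in\cP^\sigma$ and $r(m)=1$. Put $\rho=m^{k/3}$. For $h\in\R$ let $x(y)$ be the inverse of the function $y(x)=h+\int_0^x\rho$. Define
\begin{equation}\label{phi}
\varphi=x+\epsilon_k\log x_y,\qquad\epsilon_1=1,\quad\epsilon_2=-\tfrac12 .
\end{equation}
A change of $h$ translates $\varphi$ in $y$.

\begin{lemma}\label{L63}
The map $(m,h)\mapsto\varphi$ is a homeomorphism of $\{m\in\cP^\sigma:r(m)=1\}\times\R$ onto $\mathcal L^\sigma$. The solutions of \eqref{eq} with data in $\cP^1$ and $r=1$ are exactly the $m$-components of the solutions of \eqref{lag}.
\end{lemma}

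\Pf Formula \eqref{phi} is inverted by
$$
e^{x(y)}=\int_{-\infty}^ye^\varphi\quad(k=1),\qquad e^{-2x(y)}=2\int_y^\infty e^{-2\varphi}\quad(k=2).
$$
So $\mathcal L^\sigma$ is homeomorphic to the set of $x\in H^{\sigma+1}_{\rm loc}$ with $x_y>0$ and $x(y+1)=x(y)+\ell$. Inversion is continuous on the group of $H^s$ diffeomorphisms of the circle for every real $s>3/2$, see \cite{IKT13}. Since $m=(dy/dx)^{3/k}$, the first claim follows.

Evaluate $u$ and its derivatives at $x(y)$. Substitution in \eqref{fg}, with $x_y=1/\rho$, shows that
$$
\begin{aligned}
g&=x_y^{-1},& f&=x_y(u+u_x)&&(k=1),\\
g&=x_y^{1/2}(u-u_x),\quad& f&=x_y^{-1/2}u&&(k=2).
\end{aligned}
$$
In both cases $fg=u^k+\epsilon_k(u^k)_x$. Hence the periodic function $b=x_t-u^k$ satisfies
$$
\varphi_t-fg=b+\epsilon_kb_y/x_y .
$$
The right side vanishes only if $b=Ce^{-x/\epsilon_k}$, and periodicity forces $C=0$. Thus \eqref{lag} is equivalent to $x_t=u^k(x,t)$.

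If this equation holds, then the image $\rho\,dx$ of $dy$ obeys $\rho_t+(u^k\rho)_x=0$. For positive $m\in H^1$ this is \eqref{eq}. Conversely, let $m$ solve \eqref{eq} with $m(0)>0$. Then $u$ is continuous in time with values in $C^2$. Transport $x(y)$ by the flow of $u^k$. Integrating \eqref{eq} along this flow shows that $m$ stays positive and that $\rho x_y=1$ persists. Hence $\varphi$ solves \eqref{lag}. \BBox

\subsection{Proofs of the main results}
\mbox{}\medskip

\noindent{\bf Proof of Theorem \ref{T3}.}
If $m(x,t)$ is a solution, so is $r\,m(x,r^kt)$ for $r>0$. We therefore put $z_n(m)=z_n(m/r(m))$ and assume $r=1$. In general the frequencies are multiplied by $r^k$.

We have $\vartheta(\varphi(\cdot+h))=\vartheta(\varphi)+\ell h$. So each $m$ has exactly one representative $\varphi$ with $\vartheta(\varphi)=0$, and it depends continuously on $m$. Let $z_n(m)$ be the $n$-th Fourier coefficient of $\cB(\varphi')$. The map $\varphi\mapsto\varphi'$ is a homeomorphism of $\{\varphi\in\mathcal L^\sigma:\vartheta=0\}$ onto $\ell+\cH_0^{\sigma-1}$. By Lemma \ref{L63} and Theorem \ref{T2}, $m\mapsto(z_n)$ is a homeomorphism onto $h^{\sigma-1}$.

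The representative of $m(\cdot+h)$ is $\varphi(\cdot+h/\ell)-h$. This gives the rule for translations.

By Lemma \ref{L62}, $w(t)$ stays in a compact set, so solutions of \eqref{lag} are global. By \eqref{lin} and Theorem \ref{T2} they are continuous in $\mathcal L^\sigma$ if they start there. Lemma \ref{L63} now gives existence and uniqueness for \eqref{eq}.

If $\vartheta(\varphi(0))=0$, then $\vartheta(\varphi(t))=at$. So the representative of $m(t)$ is $\varphi(\cdot-at/\ell,t)$. This proves \eqref{rot} with $\varpi_n=\nu_n+2\pi na/\ell$. \BBox

\noindent{\bf Proof of Corollary \ref{C}.}
i) Fix $m(0)$. Let $F(\theta)$ be the momentum with coordinates $r$ and $(e^{-i\theta_n}z_n)$. The map $F:\mathbb G\to\cP^\sigma$ is continuous, and $m(t)=F((\varpi_nt)_n)$. A continuous function on a compact abelian group is almost periodic along each one-parameter subgroup. The bounds hold because $\cT(m(0))=F(\mathbb G)$ is a compact subset of $\cP^\sigma$.

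ii) Finitely supported sequences are dense in $h^{\sigma-1}$ and belong to every $h^s$. For them $F$ depends on finitely many angles.

iii) If $m^j\to m$, then in the coordinates $(r,z)$ the invariant tori $\cT(m^j)$ converge to $\cT(m)$ in the Hausdorff distance. The inverse coordinate map is continuous and $\cT(m)$ is compact. So the tori converge in $H^\sigma$ as well. This is stability.

Let $m$ be a traveling wave of speed $C$, with $r=1$. Then $\varpi_n=2\pi nC/\ell$ whenever $z_n\ne0$. The frequencies are constant on $\cT(m)$, so all its points are traveling waves of speed $C$. For each of them the continuity equation gives $\rho(C-u^k)=b$ with a constant $b$.

Along such a wave $x_y$ and $w$ change only by translation. So $G(z)$ and $\av{\log x_y}$ are constant in time, and
$$
a=\frac{d\vartheta}{dt}=\av{x_t}=\int_0^\ell\rho u^kdx=C-b\ell .
$$
Hence $b$ is the same at all points of $\cT(m)$. If $b=0$, then $u$ is constant, and the claim is clear. Otherwise all points of $\cT(m)$ solve the same equation
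$$
u-u_{xx}=\Big(\frac b{C-u^k}\Big)^{3/k}.
$$
Therefore $(u(0),u_x(0))$ embeds $\cT(m)$ in $\R^2$. A two-dimensional torus does not embed in the plane, so at most one $z_n$ is nonzero. By the rule for translations, $\cT(m)$ is the set of translates of $m$. \BBox

\end{document}
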